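# Sharp counting exponents for geometrically infinite Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the range of the polynomial correction to orbit growth for finitely generated, geometrically infinite Kleinian groups. No lower bound on the injectivity radius is assumed, and cusps are allowed. The exponents 1/2 and 3/2 found by Boulanger for positive injectivity radius become intervals that depend on the Euler characteristic of the degenerate ends. All four endpoints are attained.

## 1. Introduction

A Kleinian group is here a discrete torsion-free subgroup $\Gamma<\mathrm{PSL}_2(\mathbb C)$. Let $M=\mathbb H^3/\Gamma$, let $\Lambda$ be the limit set, and let $p_t$ be the heat kernel of $M$. Put
$$N(x,y,\rho)=\#\{\gamma\in\Gamma: d(x,\gamma y)\le\rho\}.$$

### Known results

For non-elementary geometrically finite groups, $N\sim Ce^{\delta\rho}$; see [R]. Suppose from now on that $\Gamma$ is finitely generated and geometrically infinite. Then the critical exponent is $2$ [BJ], and $N=o(e^{2\rho})$ [R]. More is known for abelian covers [Ep, PS]. Spectral bounds for general Kleinian groups are studied in [X].

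Assuming that $M$ has **positive injectivity radius**, Boulanger [B1] proved $N\le Ce^{2\rho}/\rho$ when $\Lambda\ne S^2$. Under a further monotonicity hypothesis he proved
$$N\asymp e^{2\rho}\rho^{-1/2}\quad(\Lambda=S^2),\qquad N\asymp e^{2\rho}\rho^{-3/2}\quad(\Lambda\ne S^2).$$
He later removed the monotonicity hypothesis by the following result, which we shall use.

**Theorem [B2].** *If $p_t(x,x)\ge t^{-b}$ for some $x,b$ and all large $t$, then for every $x$*
$$N(x,x,\rho)\sim\tfrac\pi2\,e^{2\rho}\,p_{\rho/2}(x,x).\tag{1.1}$$

To my knowledge these are the best previous estimates for this class of groups. In [B2], removing the injectivity radius hypothesis is named as the next problem.

### New results

By tameness [A1, CG], the complement of the cusps of $M$ is the union of a compact set and finitely many ends $S\times[0,\infty)$, with $S$ a compact surface. Each end is either *geometrically finite*, and can then be taken disjoint from the convex core, or *degenerate*. At least one end is degenerate, and $\Lambda=S^2$ exactly when all are. Define
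$$k=k(\Gamma)=\max\{|\chi(S)|: S\times[0,\infty)\text{ is a degenerate end}\}.$$

**Theorem A.** *Let $\Gamma$ be a finitely generated, geometrically infinite Kleinian group. Then (1.1) holds. For all $x,y$ and $\epsilon>0$ there are $c,C>0$ such that, for large $\rho$,*
$$c\,\rho^{-\frac{k+1}4-\epsilon}\le e^{-2\rho}N(x,y,\rho)\le C\rho^{-\frac12}\qquad\text{if }\Lambda=S^2,$$
$$c\,\rho^{-\frac{k+5}4-\epsilon}\le e^{-2\rho}N(x,y,\rho)\le C\rho^{-1-2^{-k}}\log\rho\qquad\text{if }\Lambda\ne S^2.$$

Write $N(x,y,\rho)=e^{2\rho}\rho^{-\alpha(\rho)}$.

**Theorem B.** *For each $k\ge1$ there are such groups $\Gamma,\Gamma'$, with $k(\Gamma)=k(\Gamma')=k$, $\Lambda_\Gamma=S^2$ and $\Lambda_{\Gamma'}\neq S^2$, for which the sets of limit points of $\alpha(\rho)$ are respectively*
$$\Big[\frac12,\frac{k+1}4\Big]\qquad\text{and}\qquad\Big[1+2^{-k},\frac{k+5}4\Big].$$

Thus the bound $e^{2\rho}/\rho$ of [B1] holds, with a power saving, without any injectivity radius hypothesis. The exponents $1/2$ and $3/2$ persist for all degenerate punctured torus groups ($k=1$), but can fail for every $k\ge2$. I do not claim that the factors $\rho^{-\epsilon}$ and $\log\rho$ are optimal.

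We use the bilipschitz model theorem, stated in §3. It is published for ends that are incompressible relative to the cusps [Mi, BCM], which covers all surface groups and our examples. For compressible ends it is proved in Bowditch's manuscript [Bo2]; see also [Mj, Appendix]. A reader who wishes to rely only on refereed sources should assume incompressibility in Theorem A.

### Conventions

Put $\theta=2^{-k}$, $\Delta=\operatorname{div}\nabla$ and $\mathcal R_\lambda=(\lambda-\Delta)^{-1}$. On $M$ and on graphs, respectively, let
$$\mathcal E_\lambda(u)=\int|\nabla u|^2+\lambda u^2,\qquad \mathcal E_\lambda(f)=\sum_e df(e)^2+\lambda\sum_v f(v)^2 .$$
For a nonzero, bounded, compactly supported $f\ge0$ on $M$, put $P(t)=\langle e^{t\Delta}f,f\rangle$. Both $P(t)$ and $p_t(x,x)$ decrease. The local parabolic Harnack inequality therefore gives, for nonempty compact $K$ and $t\ge2$,
$$P(t)\asymp p_t(x,x)\asymp p_{t+1}(x,x)\asymp\sup_{K\times K}p_t .$$
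Once (1.1) holds, the triangle inequality gives $N(x,y,\rho)\asymp e^{2\rho}P(\rho/2)$. So it suffices to prove the analogues of Theorems A and B for $P(t)$.

## 2. Graphs of bounded width

A graph with vertex set contained in $\mathbb N$ has *width at most $k$* if, for every $n$, at most $k$ edges join $\{v\le n\}$ to $\{v>n\}$. Multiple edges are allowed. At most $2k$ edges leave any interval of vertices. Constants in this section depend only on $k$.

If $v$ lies in a connected graph with at least $L\ge1$ vertices, then
$$f(v)^2\le 2L\,\mathcal E_{L^{-2}}(f).\tag{2.1}$$
To see this, compare $f(v)$ with the minimum of $|f|$ on a connected set of $\lceil L\rceil$ vertices containing $v$.

**Lemma 2.1.** *Let $v$ be a vertex of a graph of width at most $k$, and let $0<\lambda\le1$. There is a finitely supported $f$ with $0\le f\le1$, $f(v)=1$ and $\mathcal E_\lambda(f)\le C\lambda^{\theta}$.*

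*Proof.* We induct on $k$; the case $k=0$ is trivial. We may assume the graph connected. Let $V_0$ consist of the least vertex. Let $V_{i+1}$ consist of the vertices after $V_i$, up to the last neighbour $b$ of $V_0\cup\dots\cup V_i$. Edges join only equal or consecutive $V_i$. An edge from an earlier set to $b$ passes over all of $V_{i+1}$, so the graph induced on $V_{i+1}$ has width at most $k-1$.

Taking a maximum of at most $2k+1$ functions given by induction, we obtain $f_i$ on $V_i$ with $\mathcal E_\lambda(f_i)\le C\lambda^{2\theta}$. It equals $1$ at the endpoints of edges leaving $V_i$, and at $v$ if $v\in V_i$. Suppose $v\in V_{i_0}$ and put $n=\lceil\lambda^{-\theta}\rceil$. Define $f=(1-|i-i_0|/n)_+f_i$ on $V_i$. Then
$$\mathcal E_\lambda(f)\le Cn(\lambda^{2\theta}+n^{-2})\le C\lambda^\theta.\qquad\square$$

The exponent $2^{-k}$ is that of the iterated comb [CR]. Part (a) of the next lemma corresponds to the polynomial growth theorem of [BCM, Bo1].

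**Lemma 2.2.** *Let $o$ be a vertex of a graph of width at most $k$.*

*(a) For $r\ge1$, the ball $B(o,r)$ has at most $Cr^k$ vertices.*

*(b) For $L,R\ge2$ there are edge lengths $\ell(e)\in\{L^{-1},L^{-1/2}\}$ such that, for all $f$,*
$$\sum_e\ell(e)^2\max_{v\in e}f(v)^2\le C\log(RL)\,\mathcal E_{L^{-2}}(f),\qquad \#\{d_\ell(o,\cdot)\le R\}\le CR^kL^{\frac{k+1}2}.$$

*Proof.* The *trunk* of a finite rooted tree is the union of the paths from the root to its least and greatest vertices. Its *branches* are the components left after deleting the trunk. If the tree has width at most $j$, its branches have width at most $j-1$. Applying this inductively to a shortest-path tree proves (a).

For (b), let $G'$ be the graph induced on $B(o,RL)$. Bisect its vertex set repeatedly into intervals, down to singletons. By (a) there are $O(\log RL)$ generations. Call an edge of $G'$ *heavy* if, for one of these intervals $I$, it leaves $I$ from a component of $G'[I]$ having at least $L$ vertices. Give heavy edges length $L^{-1/2}$ and all other edges length $L^{-1}$. Within one generation the components are disjoint, and at most $2k$ edges leave each. Applying (2.1) to them gives the first inequality.

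Let $\mathcal T\subset G'$ be an $\ell$-shortest-path tree of $\{d_\ell(o,\cdot)\le R\}$. Its descending paths have at most $RL$ edges, of which at most $R\sqrt L$ are heavy. Let $n_j$ be the largest size of a subtree of width at most $j$, rooted at its vertex nearest $o$. As in (a), $n_1\le CRL$.

Deleting heavy edges cuts the trunk of a subtree into at most $2R\sqrt L+1$ connected pieces $\sigma$. We claim that $\sigma$, together with all but $4k$ of the branches attached to it, has at most $4kL$ vertices.

This is clear if $\sigma$ is one vertex. Otherwise let $I_1,I_2$ be the halves of the smallest interval of the bisection containing $\sigma$. Every component of $G'[I_i]$ that meets $\sigma$ is joined to the complement of $I_i$ by an edge of $\sigma$. That edge is not heavy, so the component has fewer than $L$ vertices. There are at most $4k$ such components. A branch attached to $\sigma$, taken with its attaching edge, either lies in one of them or uses one of the at most $4k$ edges leaving $I_1$ or $I_2$. Branches are disjoint, so the claim follows.

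Hence $n_j\le CR\sqrt L\,(L+n_{j-1})$, which gives the second inequality. $\square$

## 3. The geometry of $M$

Constants may now depend on $M$.

### The thick part

**Model theorem** ([Mi, §8], [BCM], [Bo2]). *A degenerate end $E=S\times[0,\infty)$ is, outside a compact set, bilipschitz to a model built from a sequence of pants decompositions of $S$ related by elementary moves. Each move contributes a compact block, of one of two isometry types. The bottom of the block consists of the pairs of pants that the move destroys, and its top of those it creates. Blocks are glued isometrically along these pants. The remaining boundary consists of flat annuli facing the cusps and flat tori, which are filled with hyperbolic tubes.*

Let $G_E$ have vertices $0,1,2,\dots$ and one edge for each pair of pants. The edge joins the move creating it (or $0$, for the initial pants) to the move destroying it. A pants decomposition has $|\chi(S)|$ pants, so $G_E$ has width at most $k$. It is connected.

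The thick part of a model tube lies within bounded distance of its boundary, and bilipschitz maps distort small injectivity radii boundedly. Thus the thick part of $E$, with its path metric, is quasi-isometric to $G_E$. Let $G$ be the union of the $G_E$, with their vertices $0$ identified to a root $o$.

Fix a small Margulis number. A *thin region* is a cusp, or a Margulis tube of radius at least a large constant that lies in the interior of a degenerate end. Let $X$ be $M$ minus the thin regions and the geometrically finite ends. The injectivity radius is bounded below on $X$. There is a quasi-isometry $v\mapsto x_v$ from $G$ to $X$ with its path metric.

Let $\bar u(v)$ be the mean of $u$ on $B(x_v,1)$. For fixed $D\ge1$ the balls $B(x_v,D)$ have bounded overlap. The local Poincaré inequality gives
$$\mathcal E_\lambda(\bar u)\le C\mathcal E_\lambda(u),\qquad \int_{B(x_v,D)}u^2\le C_D\Big(\bar u(v)^2+\int_{B(x_v,D)}|\nabla u|^2\Big).\tag{3.1}$$

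### Thin regions

The boundary of a thin region $T$ is a flat torus or cylinder with systole $\asymp1$. The closed geodesics parallel to a shortest one are the fibres of a Riemannian submersion $s:\partial T\to\mathbb R/a\mathbb Z$. Here $c\le a\le\infty$, and $a=\infty$ means that the target is $\mathbb R$.

Extend $s$ to be constant on normal geodesics. Put $h=d(\cdot,\partial T)$ and $z=e^h$. Let $R_T$ be the radius of $T$, infinite for a cusp. In a tube the meridian has length $2\pi\sinh R_T$ and is not a fibre, so $a\le Ce^{R_T}$.

We use these coordinates only on $T^*=\{h\le R_T-1\}$. The standard formulas for the tube and cusp metrics give the following facts there, with uniform constants.

* The metric is comparable to $dh^2+z^{-2}g_{\partial T}$. After integration over fibres, the volume element is $\asymp z^{-2}\,ds\,dh$.
* The function $s$ is harmonic, $\nabla s\perp\nabla h$, and $|\nabla s|\asymp z$.
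* There is a harmonic function $Z$ of $h$ alone with $Z\asymp|\nabla Z|\asymp z^2$. Take $Z=z^2$ in a cusp and $Z=e^{2R_T}\log\coth(R_T-h)$ in a tube.

Arrange that the frontier of each end meets the cusps along fibres. A degenerate end $E$ then adjoins finitely many *half-cusps*, each written as $\{s>0\}$. Let $\Omega_E$ be the interior of the union of $E$ and these half-cusps.

The part of the convex core outside $\bigcup\Omega_E$ has finite volume. Indeed, it lies in a compact set together with rank-two cusps and parts of rank-one cusps on which $s$ is bounded.

### Extending functions

Choose a uniformly Lipschitz partition of unity $(\beta_v)$ on $X$, with $\beta_v$ supported boundedly close to $x_v$. Averaging in collars, we make each $\beta_v$ constant on the fibres of each $\partial T$. For $f$ on $G$ put $\hat f=\sum f(v)\beta_v$.

When $a<\infty$, put $h_a=\max(1,\log a-C_0)$, with $C_0$ fixed so that $h_a+2\le R_T$. The *capped extension* of a function $f(s)$ equals $f(s)$ for $h\le h_a$, equals the mean of $f$ for $h\ge h_a+1$, and is linear in $h$ in between.

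**Lemma 3.1.** *For large $t$, a Lipschitz function $f(s)$ with values in $[0,1]$ has an extension to $T$ with values in $[0,1]$ and*
$$\int_T|\nabla f|^2+t^{-1}f^2\le C\log t\int(f'^2+t^{-1}f^2)\,ds .$$

*Proof.* If $a<\infty$ and $h_a\le\frac12\log t$, use the capped extension. Each unit of depth up to $h_a+1$ costs $C\int f'^2$. The interpolation costs $Ca^{-2}\int(f-\text{mean})^2\le C\int f'^2$.

Otherwise use $\zeta_t(h)f(s)$, where $\zeta_t$ falls linearly from $1$ to $0$ on $[\frac12\log t,\frac12\log t+1]$. This cutoff costs $Ct^{-1}\int f^2$. $\square$

**Lemma 3.2.** *For large $t$ there is a locally Lipschitz $\psi_t:M\to[0,1]$, equal to $1$ off $\bigcup\Omega_E$, with*
$$\int_{\bigcup\Omega_E}|\nabla\psi_t|^2+t^{-1}\psi_t^2\le Ct^{-\theta}\log t .$$

*Proof.* By Lemma 2.1 there is $f$ on $G$, equal to $1$ on a large fixed ball about $o$, with $\mathcal E_{1/t}(f)\le Ct^{-\theta}$. Use $\hat f$ on $X$ and Lemma 3.1 in the tubes. In a half-cusp use
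$$\zeta_t\hat f(s)+(1-\zeta_t)(1-s/z)_+ .$$
The first term is estimated as in Lemma 3.1. The second has bounded gradient and is supported on a set of volume $O(t^{-1/2})$. $\square$

## 4. The upper bounds

Take $f=1_{B(x_o,1)}$. By (2.1) and (3.1), $\langle f,u\rangle^2\le C\sqrt t\,\mathcal E_{1/t}(u)$ for all $u$. Hence
$$tP(t)\le e\int_0^\infty e^{-\tau/t}P(\tau)\,d\tau=e\langle\mathcal R_{1/t}f,f\rangle\le C\sqrt t .$$
This is the upper bound for $\Lambda=S^2$.

Now let $\Lambda\ne S^2$, so that $M$ is transient. Take $f$ smooth and put $g=\mathcal R_0f$, a bounded positive function. We have
$$\langle\mathcal R_\lambda f,f\rangle=\sup_u\big(2\langle f,u\rangle-\mathcal E_\lambda(u)\big),\qquad \mathcal E_0(g\psi)=\int g^2|\nabla\psi|^2+fg\psi^2 .$$
Substituting $u=g\psi$ gives
$$\int_0^\infty(1-e^{-\lambda\tau})P(\tau)\,d\tau=\inf_\psi\int fg(1-\psi)^2+g^2\big(|\nabla\psi|^2+\lambda\psi^2\big).\tag{4.1}$$
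Since $M$ is complete, any locally Lipschitz $\psi$ with finite integral is admissible.

We claim that $g\in L^2(M\setminus\bigcup\Omega_E)$. Inside the convex core this set has finite volume. Outside, let $d$ be the distance to the core. Comparison with support planes gives $\Delta d\ge2\tanh d$, as in [B1, §4]. So $e^{-3d/2}$ is superharmonic on $\{d\ge1\}$, and the maximum principle on an exhaustion gives $g\le Ce^{-3d/2}$. By Ahlfors' finiteness theorem, $\operatorname{vol}\{0<d\le r\}\le Ce^{2r}$. The claim follows.

Choose $f$ supported off $\bigcup\Omega_E$, and take $\lambda=1/t$ and $\psi=\psi_t$ in (4.1). The left side is at least $c\,tP(t)$, and the right side is at most $Ct^{-\theta}\log t$. Thus $P(t)\le Ct^{-1-\theta}\log t$.

## 5. The lower bounds

We use Lemma 2.2 to confine heat to a set of volume about $t^{(k+1)/4}$. Deep excursions into thin regions obstruct this. We suppress them with a weight $w$ and show that doing so costs only a factor $t^{O(\epsilon)}$.

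There are two cases.

* **Case I:** $\Lambda=S^2$. Put $\Omega=M$.
* **Case II:** $\Lambda\ne S^2$. Put $\Omega=\Omega_E$ for one degenerate end $E$.

Below, $T$ ranges over the thin regions in $\Omega$, and also over its half-cusps in Case II. Fix $0<\epsilon<1/4$, let $t$ be large in terms of $\epsilon$, and put $\lambda=1/t$. Until Step 5, constants without subscripts depend only on $M$.

### Step 1. A distance function

Apply Lemma 2.2 to each $G_E$ with $L=\sqrt t$ and $R=t^{2\epsilon}$. Put $\varphi=t^{-\epsilon}d_\ell(o,\cdot)$. Then
$$\varphi\ge t^{-1/2-\epsilon}d_G(o,\cdot),\qquad\#\{\varphi\le t^\epsilon\}\le Ct^{\frac{k+1}4+2k\epsilon}.\tag{5.1}$$
Let $\mu(v)=t^{-2\epsilon}\sum\ell(e)^2$, summed over the edges within a large fixed distance of $v$, and put $m=\hat\mu$. On $X$,
$$|\nabla\hat\varphi|^2\le Cm,\qquad t^{-2}\le m\le Ct^{-1/2}.$$
Extend $m$ to each $T^*$ as a function of $s$. Lemma 2.2 and (3.1) give, for fixed $H$ and $u\in C_c^\infty(\Omega)$,
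$$\int_{X\cup\{h\le H\}}m\,u^2\le C_H\,t^{-\epsilon}\mathcal E_\lambda(u).\tag{5.2}$$

### Step 2. A length scale in each thin region

Regard $m(s)$ as a function on $\mathbb R$. It is periodic if $a<\infty$, and for a half-cusp we extend it by a constant. Let $y_\pm$ be the positive solutions of $y''=my$ that decay at $\mp\infty$, normalised to have Wronskian $1$. Put $r=y_+y_-$, which is periodic if $m$ is.

The function $y_+$ increases and $y_-$ decreases, so $|r'|\le1$. Comparison with constant coefficients gives $4\inf m\le r^{-2}\le4\sup m$. With $b=r'/(2r)$, direct differentiation gives Ermakov's identity $m=b'+b^2+1/(4r^2)$. Since $|b|\le1/(2r)$, it follows that
$$\int(U'^2+mU^2)\,ds=\int\Big((U'-bU)^2+\frac{U^2}{4r^2}\Big)ds\asymp\int(U'^2+r^{-2}U^2)\,ds\tag{5.3}$$
for compactly supported $U$ on the circle or line.

Call $T$ *short* if $\sup r>a$, and *long* otherwise.

* If $T$ is short, put $q=(\max r)^{-2}$. Then $q\asymp r^{-2}$, because $r$ is $1$-Lipschitz.
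* If $T$ is long, a partition of unity at scale $r$ gives a smooth $\tilde r\asymp r$ with $|\tilde r'|\le C$ and $|\tilde r''|\le C/r$. Put $q=A\tilde r^{-2}$, where the large constant $A=A(M)$ is fixed in Step 3.

Let $q^*=q+As^{-2}$ in half-cusps, and $q^*=q$ otherwise. Then $|(q^*)''|\le CA^{-1}(q^*)^2$, with $C$ independent of $A$. Also $ct^{-2}\le q\le Ct^{-1/2}$. Long regions have $a\ge ct^{1/4}$, so their radii tend to infinity with $t$.

For $u\in C_c^\infty(\Omega)$, let $U(s,h)^2$ be the mean of $u^2$ on a fibre, and put $I(s)=\int z^{-2}U_h^2\,dh$. The form of the metric and Cauchy–Schwarz give
$$\iint U_s^2\,ds\,dh+\int I\,ds\le C\int_T|\nabla u|^2,\qquad U(s,h)^2\le2U(s,h')^2+e^{2\max(h,h')}I(s).\tag{5.4}$$

### Step 3. The weight

Fix a smooth $\zeta(h)\in[0,1]$ that vanishes near $0$ and equals $1$ for $h\ge1$. Put $F=\zeta Zq^*$ on $T^*$ for long $T$, and $F=0$ outside the long regions. In a long tube $r\le a\le Ce^{R_T}$. So $F\ge2$ at depth $R_T-1$ if $A$ is large, and we set $F=2$ beyond that depth.

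In Case II, $F$ contains the summand $F_0=A\zeta Zs^{-2}$, which is supported in the half-cusps and independent of $t$. Modify $F_0$ on a fixed bounded set so that it is smooth and nonnegative on $\Omega$, is at least $2$ near $\partial\Omega$, and has $1$ as a regular value. These properties already hold outside a bounded set.

Define $w=(1-F)_+^2$ and $\Omega'=\{w>0\}\subset\Omega$.

**Claim.** *There are bounded functions $V,\kappa\ge0$ such that*
$$\Delta w\ge-(V+\kappa)w\ \text{ on }\Omega',\qquad\int Vu^2\le\frac\epsilon2\,\mathcal E_\lambda(u)\ \text{ for }u\in C_c^\infty(\Omega).\tag{5.5}$$
*The function $\kappa$ has bounded support, is independent of $t$, and vanishes in Case I.*

*Proof.* On $\Omega'$ we have
$$\Delta w=2|\nabla F|^2-2(1-F)\Delta F .$$
In a long region, where $h\ge1$ and $F$ is unmodified,
$$|\nabla F|^2\ge cz^4(q^*)^2,\qquad|\Delta F|=Z|\nabla s|^2|(q^*)''|\le CA^{-1}z^4(q^*)^2 .$$
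Fix $A$ so large that $\Delta w\ge0$ there.

Let $\delta>0$ be small. Choose a bounded set $K\subset\Omega$, independent of $t$ and containing the modified set, such that $q^*\le\delta$ on $\{h\le1\}\setminus K$ for large $t$. In Case I take $K=\emptyset$. On the part of $\{h\le1\}\setminus K$ in long regions, $\Delta w\ge-Cq^*w$. Put $V=Cq^*$ there and $V=0$ elsewhere.

On $K$ we have $F-F_0\to0$ in $C^2$ as $t\to\infty$. Thus on $K\cap\Omega'$ the function $\Delta F$ is bounded, and $|\nabla F|$ is bounded below where $F$ is near $1$. Hence $\Delta w\ge-C_Kw$ there. Put $\kappa=C_K1_K$, with $C_K\ge1$.

It remains to bound $V$. By (5.3), together with Hardy's inequality in half-cusps,
$$\int q^*U^2\,ds\le C\int(U_s^2+mU^2)\,ds$$
at every depth. Use (5.4) to compare depths $h\le1$ with depths $h'\in[0,H]$, and average over $h'$. This gives
$$\int_TVu^2\le C\big(H^{-1}+\delta e^{2H}\big)\int_T|\nabla u|^2+C_H\int_{T\cap\{h\le H\}}mu^2 .$$
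Sum over $T$ and use (5.2). Choose first $H$ large, then $\delta$ small, then $t$ large. $\square$

### Step 4. Extending the distance function

Extend $\hat\varphi$ to $\Omega'$ as a function of $s$ in long regions, and by the capped extension in short ones. In a short region, (5.3) with $U=1$ gives
$$(\operatorname{osc}\hat\varphi)^2\le Ca\int m\,ds\le Ca^2q\le C .$$
In both kinds of region, therefore, $|\nabla\hat\varphi|^2\le Cz^2(m+q)$.

Let $u\in C_c^\infty(\Omega')$. In a long region $U$ vanishes unless $z^2q\le C$. In a short region only the depths $h\le h_a+1$ matter, and there too $z^2q\le C$. All relevant depths are thus at most $C\log t$, and at these depths (5.4) gives
$$qU(s,h)^2\le2q\int_0^1U(s,h')^2\,dh'+CI(s).$$
Integrating over the relevant depths and using (5.3) twice, we get
$$\int_T|\nabla\hat\varphi|^2u^2\le C\iint(U_s^2+qU^2)\le C\log t\,\Big(\int_T|\nabla u|^2+\int_{T\cap\{h\le1\}}mu^2\Big).$$
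By (5.2), the function $\Phi=t^{-\epsilon/2}\hat\varphi$ therefore satisfies
$$\int|\nabla\Phi|^2u^2\le\tfrac12\mathcal E_\lambda(u).\tag{5.6}$$

The part of a thin region over a unit interval of $s$ has bounded volume. Hence $\operatorname{vol}\{\hat\varphi\le j\}\le C\#\{\varphi\le j+C\}$ for all $j\ge0$. Put $\mathcal B=\{\hat\varphi\le t^\epsilon/2\}\subset\Omega'$. By (5.1) and Lemma 2.2(a),
$$\operatorname{vol}\mathcal B\le Ct^{\frac{k+1}4+2k\epsilon},\qquad\int_{\Omega'\setminus\mathcal B}e^{-2\Phi}=O(t^{-\infty}).\tag{5.7}$$
Here $O(t^{-\infty})$ means smaller than every negative power of $t$.

### Step 5. The weighted semigroup

Constants may now depend on $\epsilon$. Let $d\nu=w^2\,d\mathrm{vol}$ on $\Omega'$. Let $Q$ be the closure in $L^2(\nu)$ of
$$Q(f)=\int(|\nabla f|^2+\kappa f^2)\,d\nu,\qquad f\in C_c^\infty(\Omega').$$
Write $\Pi_\tau$ for its semigroup and $Q_\lambda=Q+\lambda\|\cdot\|_\nu^2$. Integration by parts gives
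$$Q(f)=\mathcal E_0(wf)+\int(\Delta w/w+\kappa)(wf)^2.\tag{5.8}$$
So (5.5) implies $Q_\lambda(f)\ge\frac12\mathcal E_\lambda(wf)$. With (5.5) and (5.6) this yields
$$\int Vf^2\,d\nu\le\epsilon\,Q_\lambda(f),\qquad\int|\nabla\Phi|^2f^2\,d\nu\le Q_\lambda(f).\tag{5.9}$$

In Case I let $f_0$ be the indicator of a fixed small ball in $X$. In Case II let $f_0=\kappa$. For large $t$, $\Phi\le1$ on the support of $f_0$. Put $f_\tau=\Pi_\tau f_0$. We use Davies' computation [D], justified by first truncating $\Phi$:
$$\tfrac12\tfrac d{d\tau}\|e^\Phi f_\tau\|_\nu^2=-Q(e^\Phi f_\tau)+\int|\nabla\Phi|^2e^{2\Phi}f_\tau^2\,d\nu\le\lambda\|e^\Phi f_\tau\|_\nu^2 .$$
Hence
$$\|e^\Phi f_\tau\|_\nu\le C\qquad(0\le\tau\le2t).\tag{5.10}$$

Next we bound the mass $\mathfrak m=\int f_{2t}\,d\nu$ from below. The functions $\psi_n$ of Lemma 3.2 lie in the domain of $Q$. Indeed, they are bounded and in $H^1(\Omega)$, the manifold $M$ is complete, and $w^2$ vanishes to fourth order on $\partial\Omega'$. As $n\to\infty$ their gradient energies tend to $0$, and they tend locally to $1$. So the form without $\kappa$ is recurrent, hence conservative [FOT, §1.6]. In Case I it follows that $\mathfrak m=\int f_0\,d\nu=c$.

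In Case II, conservativeness gives $\sigma:=\Pi_t1=1-\eta$, where $\eta=\int_0^tf_\tau\,d\tau$. Since $Q(\eta)=\langle\kappa-\Pi_t\kappa,\eta\rangle_\nu$, we have
$$\int(|\nabla\sigma|^2+\kappa\sigma^2)\,d\nu=\langle\kappa,1-\eta-\Pi_t\eta\rangle_\nu=\langle\kappa,\Pi_{2t}1\rangle_\nu=\mathfrak m .$$
A tail of a fixed geodesic ray of $G_E$ gives a chain of uniformly overlapping small balls in $X\cap E$, of bounded multiplicity, on which $w=1$. We may assume that $K$ was chosen to contain the first ball. By (5.1), the chain has left $\mathcal B$ after $O(t^{1/2+2\epsilon})$ steps. On the ball then reached, (5.10) shows that $\sigma$ has mean $1-o(1)$. The Poincaré and Cauchy–Schwarz inequalities along the chain give
$$\mathfrak m\ge ct^{-1/2-2\epsilon}.$$
This is an analogue of the return-time bound for graphs in [GN].

In both cases, (5.7) and (5.10) give $\mathfrak m\le(\operatorname{vol}\mathcal B)^{1/2}\|f_{2t}\|_\nu+O(t^{-\infty})$. Therefore
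$$\|f_{2t}\|_\nu^2\ge c\,\mathfrak m^2\,t^{-\frac{k+1}4-2k\epsilon}.\tag{5.11}$$

### Step 6. Removing the weight

Let $\Pi^\beta_\tau$ be the semigroup of $Q+\beta V$, and put $J(\beta)=\langle\Pi^\beta_{4t}f_0,f_0\rangle_\nu$. By the Feynman–Kac formula and Hölder's inequality, $J$ is log-convex. Hence
$$J(0)^{1+\epsilon}\le J(1)\,J(-1/\epsilon)^\epsilon .$$
Here $J(0)=\|f_{2t}\|_\nu^2$, and (5.9) gives $J(-1/\epsilon)\le e^4\|f_0\|_\nu^2\le C$.

By (5.8) and (5.5), multiplication by $w$ turns $Q+V$ into the form of the Dirichlet Laplacian on $\Omega'$ plus a nonnegative potential. Its semigroup is dominated by $e^{\tau\Delta}$, so $J(1)\le CP(4t)$. With (5.11),
$$P(4t)\ge c\Big(\mathfrak m^2\,t^{-\frac{k+1}4-2k\epsilon}\Big)^{1+\epsilon}.$$
Since $\epsilon$ is arbitrary, this gives the exponent $(k+1)/4$ in Case I and $(k+5)/4$ in Case II. Boulanger's theorem now applies, and Theorem A follows. $\square$

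## 6. Proof of Theorem B

For $k=1$, take doubly and singly degenerate punctured torus groups and apply Theorem A. Let $k\ge2$. We glue blocks along thrice-punctured spheres and then Dehn fill, in the spirit of [A2].

### 6.1 Manifolds from words

Let $S_1$ be a one-holed torus. Obtain $S_j$ from $S_{j-1}$ by gluing a pair of pants $Y_j$ along all of $\partial S_{j-1}$, which has one or two components. Put $S=S_k$, so $|\chi(S)|=k$. A nonseparating curve in $S_1$ and the curves $\partial S_j$, $j<k$, cut $S$ into pants $Y_1,\dots,Y_k$. Let $\mathcal P_j$ be the induced pants decomposition of $S_j$.

Choose a homeomorphism $\phi_j$ of $S_j$, fixing the boundary, such that $\mathcal P_j$ and $\phi_j\mathcal P_j$ share no curve. Let $\mathsf B_j$ be the convex core of the maximally cusped surface group with these two decompositions parabolic on the bottom and top. It exists by Thurston's hyperbolisation theorem; see [KMS]. It has finite volume. Its bottom and top each consist of $j$ totally geodesic thrice-punctured spheres, labelled $Y_1,\dots,Y_j$ (using $\phi_j$ on the top).

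Consider an infinite word in letters $b_1,\dots,b_k$ that starts with $b_k$ and contains it infinitely often. Take a copy of $\mathsf B_j$ for each occurrence of $b_j$. Glue its top $Y_i$ to the bottom $Y_i$ of the next letter of index at least $i$. Double the result along the bottom of the first block, which we call level $0$. This gives a complete hyperbolic manifold $M^\circ$, homeomorphic to $\operatorname{int}S\times\mathbb R$ minus a locally finite family of level curves.

Fill all these curves except those at level $0$, symmetrically, along slopes meeting the surface framing once. Such a filling amounts to regluing a level surface by Dehn twists. The filled manifold $M$ is therefore $\operatorname{int}S\times\mathbb R$ minus finitely many curves. Choose the slopes so long that their normalised lengths $L_i$ have $\sum L_i^{-2}$ very small.

We use the uniform filling theorem ([HK], [BB], [FPS, Theorem 1.2]). It says that for each small $\varepsilon_0$, if $\sum L_i^{-2}$ is small enough in terms of $\varepsilon_0$ alone, a filling of a finite-volume hyperbolic manifold is hyperbolic with short geodesic cores. Moreover, the $\varepsilon_0$-thick part of either manifold includes naturally and $2$-bilipschitzly in the $\varepsilon_0/1.2$-thick part of the other.

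Apply this to the doubles of finite initial stacks ending in $b_k$, filling the curves interior to the stack and to its mirror image. Along this sequence, the tube of any given curve has bounded meridian length, hence bounded radius. A geometric limit is thus a complete hyperbolic metric on $M$, with thick part bilipschitz to that of $M^\circ$. Its two ends $S\times[0,\infty)$ contain exiting closed geodesics, so they are degenerate. This defines $\Gamma$.

By symmetry the pants at level $0$ are totally geodesic. Cut $M$ along the level-$0$ copy of $Y_1$ and attach two Fuchsian funnels. This gives $M'=\mathbb H^3/\Gamma'$, with the same degenerate ends and $\Lambda_{\Gamma'}\neq S^2$. Since $k\ge2$, the punctures of $Y_1$ lie in rank-two cusps of $M$. So the union $O\subset M'$ of the funnels and their adjoining cusps has compact frontier.

In both manifolds we may take for $G$ the adjacency graph of the blocks, rooted at the first letter. Consecutive letters are adjacent. So are two letters $b_j$ with only smaller letters between them. Everything below is done on both mirror halves.

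### 6.2 The word

For an integer $n$, define *combs*
$$\mathsf C_0=\emptyset,\qquad\mathsf C_j=(b_j\mathsf C_{j-1})^n .$$
For an integer $L$, put $t_L=(L\log L)^2$ and $n_L=\lceil e^{t_L}\rceil$, and define *traps*
$$\mathsf W_1=b_1^{n_L},\qquad\mathsf W_j=b_j^L\,(\mathsf W_{j-1}b_j)^{n_L}\,b_j^L .$$
Our word alternates combs $\mathsf C_k$ and traps $\mathsf W_k$. The parameters grow so fast that at most $\log n$ letters precede each comb, and at most $L$ letters precede each trap.

The function $-\log P(t)/\log t$ is continuous. By Theorem A, it suffices to show that its lower and upper limits reach the stated endpoints. We write $\lessapprox$ for inequality up to a constant times a power of $\log t$, and put $\lambda=1/t$.

### 6.3 The left endpoints

**The manifold $M$.** Let $t=t_L$. Take the function on $G$ that equals $1$ before the trap, falls linearly to $0$ along its initial $b_k^L$, and vanishes afterwards. Its energy $\mathcal E_\lambda$ is $O(1/L)$. Lemma 3.1 extends it to a function $\psi$ with
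$$\mathcal E_\lambda(\psi)\lessapprox t^{-1/2},\tag{6.1}$$
and $\psi=1$ on any given compact set once $L$ is large. Hence $t^{1/2}\lessapprox\langle\mathcal R_\lambda f,f\rangle$ along these times. This excludes $P(\tau)=O(\tau^{-1/2-\delta})$ for every $\delta>0$.

**The manifold $M'$.** Let $t=n^2$ for a comb. The first letter $v$ of $\mathsf C_j$ satisfies
$$u(v)^2\le Ct^{2^{-j}}\mathcal E_\lambda(u|_{\mathsf C_j})$$
for every function $u$ on $G$. For $j=1$ this is (2.1). Given the case $j-1$, the sum of $t^{-2^{1-j}}u^2$ over the path of letters $b_j$ is at most $C\mathcal E_\lambda(u|_{\mathsf C_j})$. Applying (2.1) to that path gives the case $j$. Since at most $\log n$ letters precede the comb, $u(o)^2\le Ct^\theta\mathcal E_\lambda(u)$.

The manifold $M$ is recurrent by Lemma 3.2. Hence Brownian motion in $M'$ started outside $O$ almost surely hits a fixed compact set. It follows that $\mathcal R_0f\ge c$ on any fixed neighbourhood of $X$ of bounded width. Take $f>0$ on $\overline{B(x_o,1)}$. By (4.1) and (3.1),
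$$\int_0^\infty(1-e^{-\tau/t})P(\tau)\,d\tau\ge c\inf_{b\in\mathbb R}\big((1-b)^2+t^{-\theta}b^2\big)\ge ct^{-\theta}.$$
This excludes $P(\tau)=O(\tau^{-1-\theta-\delta})$ for every $\delta>0$.

### 6.4 The right endpoints

We treat $M$ and $M'$ together. Fix a trap, and put $t=t_L$ and $g=\mathcal R_\lambda f$. Let $K_0$ be a fixed large compact domain containing $\operatorname{supp}f$, to which we add $O$ in the case of $M'$. Put $A_t=\max_{\partial K_0}g$. By §4,
$$A_t\le C\sqrt t\ \text{ in }M,\qquad A_t\le C\ \text{ in }M'.\tag{6.2}$$

**Decay through one level.** For $j\ge2$, the *spine* of an occurrence of $\mathsf W_j$ is the path of letters $b_j$ flanking its copies of $\mathsf W_{j-1}$. We attach a domain $\mathcal U$ to each occurrence of each $\mathsf W_j$.

* For $j=k$, let $\mathcal U$ be the complement of $K_0$.
* For $j<k$, let $\mathcal U$ be the union of the thick parts of its blocks and the tubes that touch them.

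The letter $b_{j+1}$ replaces every curve of $\mathcal P_j\cup\partial S_j$. So for $j<k$, the frontier of $\mathcal U$ lies in the two flanking blocks, which belong to the spine of the enclosing $\mathsf W_{j+1}$.

Let $j\ge2$. Let $u$ minimise the energy $\mathcal E_\lambda^{\mathcal U}$ on $\mathcal U$ subject to $u=1$ on $\partial\mathcal U$, and let $\mathfrak c$ be the minimum. Linear cutoffs along the runs $b_j^L$, as in (6.1), give $\mathfrak c\lessapprox t^{-1/2}$.

For $0<b\le1$, the function $u\wedge b-bu$ vanishes on $\partial\mathcal U$. Thus $\mathcal E_\lambda^{\mathcal U}(u,u\wedge b)=b\mathfrak c$. Consequently, letting $b\to0$ for the second inequality,
$$\mathcal E_\lambda^{\mathcal U}(u\wedge b)\le b\,\mathfrak c,\qquad\lambda\int_{\mathcal U}u\le\mathfrak c.\tag{6.3}$$

Apply (2.1) first to the copies of $\mathsf W_{j-1}$ and then to the spine, and use (3.1). For every spine letter $v$ and every $\psi\in H^1(\mathcal U)$ this gives
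$$\bar\psi(v)^2\le Ct^{1/4}\mathcal E_\lambda^{\mathcal U}(\psi).$$
Take $\psi=u\wedge b$ with $b=\inf_{B(x_v,1)}u$. Then (6.3) gives $b\le Ct^{1/4}\mathfrak c$. By Harnack's inequality, $u\lessapprox t^{-1/4}$ on the spine blocks.

**Decay through the trap.** The maximum principle gives $g\le(\max_{\partial\mathcal U}g)\,u$ on $\mathcal U$. Use this for $j=k,\dots,2$, and then use the maximum principle on the domains of the $\mathsf W_1$. On every block $b_1$ of the trap we obtain
$$g\lessapprox A_t\,t^{-(k-1)/4}.$$
Also, (6.3) for $j=k$ gives $\lambda\int_{K_0^c}g\lessapprox A_t\,t^{-1/2}$.

Let $\mathcal D$ consist of the letters $b_1$ of the trap and all letters after the trap. We claim that
$$\lambda^2\sum_{v\in\mathcal D}\bar g(v)^2\lessapprox A_t^2\,t^{-(k+5)/4}.\tag{6.4}$$
For the letters in the trap, multiply the last two bounds.

The later letters are at graph distance at least $n_L$ from $o$. A path of length $d$ with endpoints in $X$ can be replaced by one in $X$ of length at most $Ce^{2d}$, by pushing it out of the thin regions. So these letters are at hyperbolic distance at least $ct$ from $x_o$. Their contribution is $O(t^{-\infty})$ by the standard Agmon estimate $\|e^{\sqrt\lambda\,d(x_o,\cdot)/2}g\|_2\le C/\lambda$. This proves (6.4).

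**A Poincaré inequality.** For all $u\in H^1$,
$$\|u\|_2^2\le CL^2\mathcal E_0(u)+C\sum_{v\in\mathcal D}\bar u(v)^2.\tag{6.5}$$
Indeed, any $CL$ consecutive letters form a path containing at least $L$ letters of $\mathcal D$. The Poincaré inequality on these paths bounds $\|\bar u\|_2^2$ by the right side of (6.5). It remains to check that $\|u\|_2^2\le C\mathcal E_0(u)+C\|\bar u\|_2^2$.

Near $X$ this follows from (3.1). In a thin region $\Delta h\le-2$, so the Dirichlet spectrum is bounded below by $1$, and a cutoff in the collar suffices. In the funnels, $\Delta d=2\tanh d$ similarly gives a spectral gap on $\{d\ge1\}$.

To combine these gaps on $O$, use a partition $\chi_1^2+\chi_2^2=1$ that changes slowly over $D\le d\le2D$, with $D$ a large constant. Outside a compact set, $O\cap\{d\le2D\}$ lies in the cusps. The localisation error $O(D^{-2})\|u\|_2^2$ is absorbed, and the compact set is covered by (3.1). This proves (6.5).

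**Conclusion.** Put $u_\tau=e^{\tau\Delta}(\lambda g)$. Then $0\le u_\tau\le e\lambda g$ for $\tau\le t$, and $\frac d{d\tau}\|u_\tau\|_2^2=-2\mathcal E_0(u_\tau)$. By (6.5), Gronwall's inequality and (6.4),
$$\|u_t\|_2^2\le e^{-ct/L^2}\|f\|_2^2+C\lambda^2\sum_{v\in\mathcal D}\bar g(v)^2\lessapprox A_t^2\,t^{-(k+5)/4},$$
because $t/L^2=\log^2L$. The spectral theorem and the inequality $(1+\xi)^{-1}\ge e^{-\xi}$ give $\|u_t\|_2^2\ge P(4t)$. By (6.2), along the times $t=t_L$,
$$P(4t)\lessapprox t^{-(k+1)/4}\ \text{ in }M,\qquad P(4t)\lessapprox t^{-(k+5)/4}\ \text{ in }M'.$$
This proves Theorem B. $\square$
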